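\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}
\title{Blow-up of Small Low Regularity Solutions of Quasi-linear Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that small data global existence fails for $u_{tt}=a^2(u)\Delta u$ in three space dimensions in $H^s\times H^{s-1}$ for every $2<s<\frac52$, although the problem is locally well-posed in these spaces. If $a$ is analytic near $0$ and $a'(0)\neq0$, arbitrarily small compactly supported data can blow up in polynomial time, and data with finite lifespan are dense. The nonexistence result holds for every analytic equation $g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0$ which violates the null condition. The proof uses an infinite sequence of nested waves, each of which focuses the next.
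\end{abstract}

\section{Introduction}

We consider the quasi-linear wave equation
\begin{equation}\label{a1}
u_{tt}-a^2(u)\Delta u=0,\qquad t\ge0,\ x\in\R^3,
\end{equation}
with $a(0)=1$ and initial data
\begin{equation}\label{a2}
u(0,x)=u_0(x),\qquad u_t(0,x)=u_1(x),
\end{equation}
and, more generally, the equation
\begin{equation}\label{a3}
g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0 .
\end{equation}

These are the basic scalar examples of the weak null condition of Lindblad and Rodnianski \cite{LR}. For small, smooth, localized data, global existence for \eqref{a1} is due to Lindblad \cite{L1} in the radial case and to Alinhac \cite{A} in general. Lindblad \cite{L3} extended it to \eqref{a3}. The asymptotics are studied in \cite{DP,Yu}. For large data, Speck \cite{Sp} showed that hyperbolicity can be lost when $a$ has a zero. In one space dimension, Sugiyama \cite{Su} proved global existence for large data when $a$ is increasing, uniformly positive and bounded, with bounded derivative.

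The local theory needs much less regularity. Smith and Tataru \cite{ST} proved local well-posedness in $H^s\times H^{s-1}$ for $s>2$, and Lindblad's example \cite{L2} shows that $s=2$ fails in general. Global results at low regularity have relied on symmetry or angular smoothness. Zhou and Lei \cite{ZL} proved that \eqref{a1} has global solutions for small, compactly supported, \emph{radial} data in $H^2\times H^1$. For a wider class of equations with radial data, almost global existence was obtained in \cite{HWY} for $s=2$ and by Wang \cite{W} for $s>\frac32$. Zhang and Zhou \cite{ZZ} treat equations with the null condition at the classical regularity, using angular derivatives.

This leaves a natural question. Are small compactly supported solutions of \eqref{a1} global, without symmetry, in the spaces where they exist locally? We show that the answer is no for all $2<s<\frac52$. We first specify the class of solutions.

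\begin{defn}\label{def1}
A function $u$ on $[0,T]\times\R^3$ is an \emph{admissible solution} if
\[
\partial^ju\in L^\infty([0,T];L^2_{\rm loc})\quad(j=0,1,2),\qquad \partial u\in L^1([0,T];L^\infty),
\]
and \eqref{a3} holds almost everywhere. Here $\partial$ is the space-time gradient.
\end{defn}

Admissible solutions are continuous. The solutions of \cite{ST} and of \cite{ZL} are admissible. We write $g_u=dg/du$.

\begin{thm}\label{thm1}
Assume that

$(H_1)$: the symmetric matrix $g^{\alpha\beta}(u)$ is smooth on an interval containing $0$, real analytic near $0$, and $g^{\alpha\beta}(0)={\rm diag}(-1,1,1,1)$;

$(H_2)$: $g_u^{\alpha\beta}(0)\varpi_\alpha\varpi_\beta\ne0$ for some null covector $\varpi$, which after a rotation we take to be $(1,-1,0,0)$.

Then for every sufficiently large $L$ there are data $(u_0,u_1)$, supported in $\{|x|\le\frac12,\ -\frac1{2L}\le x^1\le0\}$, such that
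\begin{align}
\|(u_0,u_1)\|_{H^s\times H^{s-1}}&\le C_sL^{s-\frac52}&&\text{for all }1\le s<\tfrac52,\label{a4}\\
\|(u_0,u_1)\|_{W^{2,\nu}\times W^{1,\nu}}&\le C_\nu L^{-\frac1\nu}&&\text{for all }1\le\nu<\infty,\label{a5}
\end{align}
and no admissible solution of \eqref{a3} on $[0,L]\times\R^3$ has initial data which agree with $(u_0,u_1)$ on the half-space $x^1>-1/L$.
\end{thm}

Hypothesis $(H_2)$ says that the classical null condition fails. For \eqref{a1} it means $a'(0)\neq0$. In the next statement hyperbolicity cannot be lost; an example is $a(u)=1+\frac12\tanh u$.

\begin{cor}\label{cor1}
Suppose that $a$, $1/a$ and all derivatives of $a$ are bounded on $\R$, that $a$ is analytic near $0$, and that $a'(0)\ne0$. Let $2<s<\frac52$, and let $T^*$ denote the lifespan of the solution of \eqref{a1}--\eqref{a2} given by \cite{ST}.

(i) For every small $\varepsilon>0$ there are data supported in the unit ball, of norm at most $\varepsilon$ in $H^s\times H^{s-1}$, for which
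\[
0<T^*\le C\varepsilon^{-\frac{2}{5-2s}},\qquad \lim_{t\to T^*}\|(u,u_t)(t)\|_{H^s\times H^{s-1}}=\infty .
\]

(ii) The data with $T^*<\infty$ are dense in $H^s\times H^{s-1}$.
\end{cor}

Thus radial symmetry cannot be removed from the theorem of Zhou and Lei, even at the price of almost half a derivative. To our knowledge this is the first example of blow-up from small localized data for \eqref{a3} in a space where the equation is locally well-posed.

\begin{rem}
Rescaling the theorem of \cite{ST} gives $T^*\ge c\varepsilon^{-2/(2s-3)}$ for all data of size $\varepsilon\le1$. Hence the exponent in (i) becomes sharp as $s\downarrow2$, and the data of Theorem \ref{thm1} have lifespan $L^{1+o(1)}$.
\end{rem}

\begin{rem}
By \eqref{a5} our data lie in $C^{1,\alpha}\times C^\alpha$ for all $\alpha<1$, but they are not smooth. We make no claim about blow-up from large smooth data or about $s\ge\frac52$, and the proof uses analyticity of $g$. We determine the solution only in a certain region, where $|u|\le CL^{-2}$ and $\partial u$ is unbounded. A singularity could appear earlier outside that region.
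\end{rem}

Several ideas in the proof come from earlier work. Building a singularity from infinitely many layers, each amplifying the next, is the method of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ,CM} for incompressible fluids; see also \cite{Dai,Zh}. As in \cite{CMZ} and in Elgindi's work \cite{E}, our singularity occurs in a well-posedness class of limited smoothness. Our limiting equation is essentially the one in \cite{L2}. The use of a characteristic foliation and its inverse density is familiar from shock formation \cite{C}, although our characteristics never cross. The new ingredient is the amplification mechanism described in section 2.

The paper has the following structure. Section 2 explains the mechanism and states the two theorems that we iterate. Section 3 collects identities and bounds on characteristic surfaces. The two theorems are proved in sections 4 and 5. In section 6 we assemble the initial data. In section 7 we prove a local uniqueness result and deduce Theorem \ref{thm1} and Corollary \ref{cor1}.

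\section{Main Estimates}

From now on the time variable in \eqref{a3} is written $x^0$. With $\kappa=2/(g_u^{\alpha\beta}(0)\varpi_\alpha\varpi_\beta)$, set
\begin{equation}\label{b1}
t=x^0/L,\qquad q=L(x^0-x^1),\qquad y=(x^2,x^3),\qquad u=\kappa L^{-2}U .
\end{equation}
The covector $\tau\,dt+\sigma\,dq+\eta\cdot dy$ equals $L\sigma\varpi+L^{-1}\tau\,dx^0+\eta\cdot dy$. Hence \eqref{a3} becomes
\begin{equation}\label{b2}
G^{\alpha\beta}(U)\partial_\alpha\partial_\beta U=0,\qquad
G(U)(\tau,\sigma,\eta)=-2\tau\sigma+2U\sigma^2+\eta\cdot\eta+O(L^{-1}).
\end{equation}
The coefficients of the error are holomorphic and $O(L^{-1})$ for $|U|<3$. For real $U$ we have $G^{tt}=L^{-2}g^{00}<0$. We call a covector \emph{future timelike} if it lies in the component of $\{G<0\}$ containing $dt$, and \emph{future causal} if it lies in the closure of that component.

For large $L$, the equation $G(U)(H,1,-\xi)=0$ has a solution
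\[
H(U,\xi)=U+\tfrac12\xi\cdot\xi+O(L^{-1}),
\]
holomorphic for $|U|,|\xi|<2$, with $H(0,0)=0$ and $H_\xi(0,0)=0$. Put
\[
n=(H,1,-\xi),\qquad m=-G^{t\alpha}n_\alpha=1+O(L^{-1}),\qquad c^{ij}=\frac{G^{ij}}{2m}.
\]
Latin indices refer to $(t,y)$.

Consider a surface $q=\phi(t,y)$. Let $D=(D_t,\nabla)$ be the derivatives in $(t,y)$ of functions restricted to it, and let $V=\partial_qU$. Unless other arguments are shown, $H$, $m$ and $c^{ij}$ are evaluated at $(U,\nabla\phi)$. The surface is characteristic when
\begin{equation}\label{eik}
D_t\phi+H(U,\nabla\phi)=0 ,
\end{equation}
and its generators are the integral curves of $\ell=D_t+H_\xi\cdot\nabla$. Since $G(n,dt)=-m<0$, the conormal $dq-d\phi$ is future causal whenever $D_t\phi+H\le0$. By Lemma \ref{lem31} below, on a characteristic surface \eqref{b2} is equivalent to
\begin{equation}\label{tr}
\ell V=c^{ij}\,(D_iD_jU-VD_iD_j\phi).
\end{equation}
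For a family of characteristic surfaces with parameter $p$ and $\partial_p\phi=hJ$, where $h$ is a constant, differentiating \eqref{eik} in $p$ gives
\begin{equation}\label{jac}
\ell J=-H_UVJ .
\end{equation}

We can now describe the mechanism. When $L=\infty$, the function $U=\lambda q$ is a solution. For $\lambda>0$ it compresses nearby characteristic surfaces: $J=e^{-\lambda t}$. It also has the characteristic paraboloid $q=-\frac\lambda2|y|^2$, whose generators $y=e^{-\lambda t}\omega$ converge exponentially. A thin wave riding on this paraboloid has its gradient multiplied by $R$ in time $\lambda^{-1}\log R$. Diffraction is negligible if its initial thickness is a little less than $R^{-1}$. A wave whose thickness and gradient are both about $R^{-1}$ has $H^s$ norm about $R^{s-5/2}$. So for $s<\frac52$ a very small wave can produce a gradient much larger than $\lambda$. That gradient plays the role of $\lambda$ for the next wave.

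To make this precise we use complex neighbourhoods. Let $[0,T]_\delta$ be the set of complex numbers at distance less than $\delta$ from $[0,T]$. For complex $t$ and $p$, let $\hat t$ and $\hat p$ be the nearest points of $[0,T]$ and $[0,1]$. All holomorphic functions below are real at real points. We parametrize a surface by $y=Y(t,\omega)$. For functions of $(t,\omega)$ or $(t,p,\omega)$, the derivative $\partial_t$ is taken at fixed $(p,\omega)$, so that
\[
\nabla=Y_\omega^{-T}\nabla_\omega,\qquad D_t=\partial_t-Y_t\cdot\nabla .
\]

\begin{defn}\label{def2}
Let $\Lambda,R\ge1$ and $0\le\beta\le\frac12$. A \emph{front of type $(\Lambda,R,\beta)$} consists of a time $T\in[\Lambda^{-1},1]$ and functions $Y,\phi_0,U_0,V_0$, holomorphic on $[0,T]_{1/\Lambda}\times\{\omega\in\mathbb C^2:|\omega|<1/\Lambda\}$, which satisfy \eqref{eik}, \eqref{tr} and $Y_t=H_\xi$. With
\[
r(t)=\exp\Big(-\int_0^t(H_UV_0)(t',0)\,dt'\Big),
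\]
we also require
\begin{gather}
|Y_\omega|\le\Lambda r(\hat t),\qquad |Y_\omega^{-1}|\le\Lambda/r(\hat t),\label{F1}\\
|U_0|+|\nabla\phi_0|+|DU_0|\le\beta,\qquad |V_0|\le\Lambda,\label{F2}\\
r(t')\le\Lambda r(t)\quad(0\le t\le t'\le T),\qquad r(T)=1/R .\label{F3}
\end{gather}
\end{defn}

The letter $C$ denotes absolute constants, independent of $L$, $\Lambda$, $R$ and the front. Exponents are fixed in the order in which they are introduced, and $C$ may depend on those already fixed. We always assume that $\Lambda$ exceeds a large absolute constant.

The first theorem attaches a thin layer behind a front.

\begin{thm}\label{thm21}
There are absolute constants $C_1,C_2\ge5$ with the following property. Given a front of type $(\Lambda,R,\beta)$, put
\[
\delta=\Lambda^{-C_1},\qquad \epsilon=\Lambda^{-C_2}\le\delta^{10},\qquad h=\epsilon^3/R .
\]
Then there are holomorphic functions $\phi,U,V,J$ of $(t,p,\omega)$ on
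\[
\mathcal M=[0,T]_\delta\times[0,1]_\delta\times\{|\omega|<\delta\}
\]
such that the following hold.

(a) $\partial_p\phi=hJ$, $\partial_pU=hJV$, and \eqref{eik}, \eqref{tr}, \eqref{jac} hold for each $p$. At $p=0$ we have $(\phi,U,V)=(\phi_0,U_0,V_0)$. At $t=0$ we have $J=1$ and $V=V_0+Np$, with a constant $0<N\le\Lambda^C/R$.

(b) $|U-U_0|+|D(\phi-\phi_0)|+|D(U-U_0)|\le\epsilon/R$ and $|V|\le\Lambda^C$. Moreover $\ell=\partial_t+b\cdot\nabla_\omega$ with $|b|\le\epsilon$.

(c) There is a nondecreasing function $\Gamma_0\ge0$ on $[0,T]$ such that $8\Lambda\le\Gamma_0(T)\le\Lambda^C$ and
\[
|\log J-\log r(\hat t)+\hat p\,\Gamma_0(\hat t)|\le C .
\]

(d) The map $(t,p,\omega)\mapsto(t,\phi,Y)$ is a diffeomorphism of the real part of $\mathcal M$ onto its image. There $U$ solves \eqref{b2} and $V=\partial_qU$. If
\[
B_*(t,\omega)=\tfrac12-\tfrac t8-8|\omega|^2/\delta^2,
\]
then $d(p-B_*)$ is future causal on $\{p=B_*\ge0,\ 0\le t\le T\}$.
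\end{thm}

The second theorem finds a new, much more strongly focused front inside the layer. We write $U[0]$ for the Cauchy data of $U$ in the coordinates $(t,q,y)$. In a layer,
\begin{equation}\label{b9}
U[0]=(U,\ D_tU+HV)|_{t=0}.
\end{equation}

\begin{thm}\label{thm22}
There is an absolute constant $C_3\ge2$ with the following property. In the situation of Theorem \ref{thm21}, let $\beta+\Lambda^{-1}\le\frac12$, $\Lambda'=(\Lambda R)^{C_3}$ and $e\le R'\le e^\Lambda$. Then there are $T'\le T$ and a smooth function $B(t,\omega)$ on $[0,T']\times\{|\omega|\le\delta/2\}$ such that the following hold.

(a) $|B-\frac14|\le\frac1{20}$, and the graph $p=B$ satisfies \eqref{eik}.

(b) There is a front of type $(\Lambda',R',\beta+\Lambda^{-1})$, with time $T'$, whose real points with $0\le t\le T'$ lie on the part $|\omega|\le\delta/16$ of this graph. Its third and fourth functions are the restrictions of $U$ and $V$.

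(c) Let $P'$ be the point of the new front with parameters $(0,0)$. On the complex ball of radius $1/\Lambda'$ about $P'$ in $\{t=0\}$, the pair $U[0]$ is holomorphic in $(q,y)$ and bounded by $\Lambda'$. The real part of this ball lies in $\{0<p<B_*\}$.
\end{thm}

The important point is that $\Lambda'$ does not depend on $R'$. We will take $R'$ larger than any fixed power of $\Lambda'$.

\section{Properties of Characteristic Surfaces}

\begin{lem}\label{lem31}
Let $U$ be smooth near a surface satisfying \eqref{eik}. On this surface,
\begin{equation}\label{c1}
G^{\alpha\beta}\partial_\alpha\partial_\beta U=2m\big[c^{ij}(D_iD_jU-VD_iD_j\phi)-\ell V\big].
\end{equation}
Moreover, if $y=Y(t,\omega)$ are its generators, then
\begin{equation}\label{c2}
2c^{ij}D_iD_j\phi=\ell\log(m\det Y_\omega)+m^{-1}G_U^{i\alpha}n_\alpha D_iU .
\end{equation}
\end{lem}

\begin{proof}
Extend $D$ to the surfaces $q=\phi+{\rm const}$, put $D_q=0$, and let $n=dq-d\phi$. Then $\partial_\alpha=D_\alpha+n_\alpha\partial_q$, and
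\[
\partial_\alpha\partial_\beta U=D_\alpha D_\beta U+VD_\alpha n_\beta+n_\alpha D_\beta V+n_\beta D_\alpha V+n_\alpha n_\beta\partial_qV .
\]
Differentiating $G(U)(H,1,-\xi)=0$ in $\xi$ gives $G^{i\alpha}n_\alpha D_i=-m\ell$. Since $G(n,n)=0$ and $D_in_j=-D_iD_j\phi$, we obtain \eqref{c1}. Taking the divergence in $(t,y)$ of the same vector identity yields
\[
G^{ij}D_iD_j\phi=\ell m+m\nabla\cdot H_\xi+G_U^{i\alpha}n_\alpha D_iU .
\]
Finally $\nabla\cdot H_\xi=\ell\log\det Y_\omega$, which gives \eqref{c2}.
\end{proof}

Identity \eqref{c2} uses only \eqref{eik} and $Y_t=H_\xi$, so it holds on every front. Fix a front, and let the subscript $0$ denote evaluation on it. Until the end of section 4 we write $\partial=(\partial_t,\nabla_\omega)$. Define
\[
J_0=\exp\Big(-\int_0^t(H_U)_0V_0\,dt'\Big),\qquad E=\exp\Big(-\int_0^tc_0^{ij}D_iD_j\phi_0\,dt'\Big).
\]
The function $E$ is the factor by which \eqref{tr} amplifies a small change of $V$. Note that $(\Lambda R)^{-1}\le r\le\Lambda$, by \eqref{F3}.

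\begin{lem}\label{lem32}
On $[0,T]_{\Lambda^{-4}}\times\{|\omega|<\Lambda^{-4}\}$ we have
\[
|\log J_0-\log r(\hat t)|\le1,\qquad|\partial\log J_0|\le\Lambda^C,\qquad\Lambda^{-C}\le|J_0E|\le\Lambda^C .
\]
The vector fields $J_0D_i$ are combinations of $\partial_t$ and $\nabla_\omega$ with holomorphic coefficients bounded by $\Lambda^C$, and
\[
|J_0D_iD_j\phi_0|+|J_0D_iD_jU_0|\le\Lambda^C .
\]
\end{lem}

\begin{proof}
By \eqref{F2}, $|\log J_0|\le C\Lambda$. Cauchy's estimate gives $|\partial\log J_0|\le C\Lambda^2$ on the domain of half the width, and the first bound follows. The assertion about $J_0D_i$ is then a consequence of \eqref{F1}. The functions $D_j\phi_0$ and $D_jU_0$ are bounded by \eqref{F2} and \eqref{eik}, so Cauchy's estimate gives the last bound.

In \eqref{c2} the last term is bounded, by \eqref{F2}. Hence $|E|^2$ is comparable to $|\det Y_\omega(0,\omega)/\det Y_\omega(t,\omega)|$. By \eqref{F1}, $\Lambda^{-2}r^2\le|\det Y_\omega|\le\Lambda^2r^2$. This gives the bounds on $J_0E$.
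\end{proof}

\begin{lem}\label{lem33}
There is $N$ with $1\le NR\le\Lambda^C$ such that
\[
\Gamma(t,\omega)=N\int_0^t(H_U)_0E\,dt'
\]
satisfies $|NE|+|\Gamma|\le\Lambda^C$ on the domain of Lemma \ref{lem32}. The function $\Gamma_0=\Gamma(\cdot,0)$ is nondecreasing on $[0,T]$, and $\Gamma_0(T)\ge8\Lambda$.
\end{lem}

\begin{proof}
At real points $(H_U)_0E\ge\Lambda^{-C}/r>0$. Since $|\frac{d}{dt}\log r|\le2\Lambda$, we have $r\le e^2/R$ on $[T-\Lambda^{-1},T]$. Thus $\Gamma_0(T)\ge\Lambda^{-C}NR$, and we take $NR$ to be a large fixed power of $\Lambda$. The upper bounds follow from $|E|\le\Lambda^CR$.
\end{proof}

\section{Construction of a Layer}

In this section we prove Theorem \ref{thm21}. We need an existence lemma for an analytic Goursat problem, which we prove with weighted norms of Nagumo's type \cite{N}. For $0<\delta_0\le1$ let $\mathcal D=\{d>0\}$, where
\[
d=1-\frac{{\rm dist}(t,[0,T])+{\rm dist}(p,[0,1])+|\omega|}{\delta_0}-\frac{|t|+|p|}{4}.
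\]
The domain $\mathcal D$ lies in the box of the form $\mathcal M$ with width $\delta_0$, and it contains the one with width $\delta_0/16$.

\begin{lem}\label{lem41}
Consider a system for $z=(z_1,\dots,z_k)$ in which each equation has one of the forms
\[
\partial_tz_j=f_j+F_j\cdot\partial z,\quad z_j|_{t=0}=0,\qquad\text{or}\qquad\partial_pz_j=f_j+F_j\cdot\partial z,\quad z_j|_{p=0}=0 .
\]
Suppose $f_j,F_j$ are holomorphic and bounded by $\eta$ on $\mathcal D\times\{|z|<2\}$. If $\eta/\delta_0$ is smaller than a constant depending only on $k$, the system has a holomorphic solution on $\mathcal D$ with $|z|\le1$.
\end{lem}

\begin{proof}
Use the norm $\|z\|=\sup|z|+\sup d^{1/2}|\partial z|$. Let $\mathcal I$ be integration in $t$ or in $p$ along the segment from $0$. For $0\le\sigma\le1$,
\[
d(\sigma t,p,\omega)\ge d(t,p,\omega)+(1-\sigma)|t|/4,
\]
and the same holds in $p$. Suppose $f$ is holomorphic and $|f|\le d^{-1/2}$. Then $|\partial f|\le C\delta_0^{-1}d^{-3/2}$ by Cauchy's estimate. Integrating, $|\mathcal If|\le C$ and $|\partial\mathcal If|\le C\delta_0^{-1}d^{-1/2}$. So $\|\mathcal If\|\le C/\delta_0$.

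For $\|z\|,\|\tilde z\|\le1$, the right-hand sides of the system are bounded by $C\eta d^{-1/2}$, and their differences by $C\eta\|z-\tilde z\|d^{-1/2}$. Hence the integrated system is a contraction of the unit ball. The iteration preserves reality at real points.
\end{proof}

\emph{Step 1. The unknowns.} Take $N$ and $\Gamma$ from Lemma \ref{lem33}. By Cauchy's estimate we can fix $C_1\ge5$ so that, with $\delta_0=16\delta$, on $\mathcal D$
\begin{equation}\label{d1}
|p\Gamma(t,\omega)-\hat p\,\Gamma_0(\hat t)|\le1,\qquad|Y_\omega(t,0)^{-1}Y_\omega(t,\omega)-I|\le\tfrac12 .
\end{equation}
In particular $|e^{-p\Gamma}|\le e$. It is here that the sign of $\Gamma_0$ matters. In this section the constants $C$ are independent of $\epsilon$, which is fixed last.

We look for a solution of the form
\begin{equation}\label{d2}
\begin{aligned}
\phi&=\phi_0+hJ_0\psi,& U&=U_0+hJ_0v,\\
V&=V_0+NE\,(p+\epsilon W),& J&=J_0\exp(-p\Gamma+\Theta).
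\end{aligned}
\end{equation}
Put $Z=\epsilon(\psi,v,\partial\psi,\partial v)$ and $z=(Z,W,\Theta)$. The symbol $\LL(\cdots)$ denotes an expression which is linear in the listed arguments, with coefficients holomorphic and bounded by $\Lambda^C$ on $\mathcal D\times\{|z|<2\}$. By Lemma \ref{lem32},
\begin{equation}\label{d3}
U-U_0,\ D(\phi-\phi_0),\ D(U-U_0)=\frac h\epsilon\LL(Z),
\end{equation}
where the coefficients depend only on $(t,\omega)$. Differentiating once more,
\begin{equation}\label{d4}
D_iD_j(\phi-\phi_0),\ D_iD_j(U-U_0)=\frac h{\epsilon J_0}\LL(Z,\partial Z).
\end{equation}
Also $\ell=\partial_t+b\cdot\nabla_\omega$, with
\begin{equation}\label{d5}
b=Y_\omega^{-1}\big(H_\xi-(H_\xi)_0\big)=\frac h{\epsilon J_0}\LL(Z).
\end{equation}
Our choice of $h$ gives
\begin{equation}\label{d6}
|h/J_0|\le\Lambda^C\epsilon^3,\qquad h/N\le\epsilon^3 .
\end{equation}

\emph{Step 2. The equations.} The conditions $\partial_p\phi=hJ$ and $\partial_pU=hJV$ read
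\[
\partial_p\psi=e^{-p\Gamma+\Theta},\qquad\partial_pv=e^{-p\Gamma+\Theta}V .
\]
Together with their derivatives in $(t,\omega)$, they give
\begin{equation}\label{d7}
\partial_pZ=\epsilon\LL(1,\partial W,\partial\Theta),\qquad Z|_{p=0}=0 .
\end{equation}

Subtract from \eqref{tr} the same equation on the front. The result is
\begin{align*}
(\partial_t+c_0^{ij}D_iD_j\phi_0)(V-V_0)={}&-b\cdot\nabla_\omega V+(c^{ij}-c_0^{ij})(D_iD_jU_0-VD_iD_j\phi_0)\\
&+c^{ij}\big(D_iD_j(U-U_0)-VD_iD_j(\phi-\phi_0)\big).
\end{align*}
The left side equals $\epsilon NE\,\partial_tW$. By \eqref{d3}--\eqref{d5} and Lemma \ref{lem32}, the right side is $\frac h{\epsilon J_0}\LL(1,\partial Z,\partial W)$, and it vanishes where $Z$ and $\partial Z$ vanish. Using $|J_0E|\ge\Lambda^{-C}$ and \eqref{d6}, we obtain
\begin{equation}\label{d8}
\partial_tW=\epsilon\LL(1,\partial Z,\partial W),\qquad W|_{t=0}=0 .
\end{equation}

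By the definitions of $J_0$ and $\Gamma$, equation \eqref{jac} becomes
\[
\partial_t\Theta=-\epsilon(H_U)_0NEW-\big(H_U-(H_U)_0\big)V-b\cdot\nabla_\omega(\log J_0-p\Gamma+\Theta).
\]
By \eqref{d3}, \eqref{d5} and \eqref{d6}, this has the form
\begin{equation}\label{d9}
\partial_t\Theta=\epsilon\LL(1,\partial\Theta),\qquad\Theta|_{t=0}=0 .
\end{equation}
If $C_2$ is large, Lemma \ref{lem41} solves \eqref{d7}--\eqref{d9} with $|z|\le1$.

\emph{Step 3. Verification.} The last components of $Z$ are indeed the derivatives of the first two, because they satisfy the same equations in $p$ and vanish at $p=0$. On $p=0$ the right side of \eqref{d8} vanishes, so $W=0$ and $V=V_0$ there. The derivatives $D_i$ commute with $\partial_p$, and hence
\[
\partial_p\big(D_t\phi+H(U,\nabla\phi)\big)=h(\ell J+H_UVJ)=0 .
\]
So \eqref{eik} holds for all $p$. This proves (a). Part (b) follows from \eqref{d2}, \eqref{d3}, \eqref{d5} and \eqref{d6} once $\Lambda^C\epsilon\le1$. Part (c) follows from \eqref{d1} and Lemma \ref{lem32}.

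At real points $\partial_p\phi>0$, and $\omega\mapsto Y(t,\omega)$ is injective by \eqref{d1}. Thus the map in (d) is a diffeomorphism, $V=\partial_qU$, and \eqref{c1} shows that $U$ solves \eqref{b2}. Write the graph $p=B_*$ as $q=\phi_*(t,y)$. Then $D\phi_*=D\phi+hJDB_*$. Since $J\le CJ_0$, Taylor's formula and \eqref{d6} give
\[
D_t\phi_*+H(U,\nabla\phi_*)=hJ\big(\ell B_*+O(hJ|\nabla B_*|^2)\big)=hJ\big(-\tfrac18+O(\Lambda^C\epsilon)\big)<0 .
\]
Therefore $d(p-B_*)=(hJ)^{-1}(dq-d\phi_*)$ is future causal. Theorem \ref{thm21} is proved.

\section{Focusing of Characteristics}

In this section we prove Theorem \ref{thm22}. Put $\mu=\Lambda R$.

\emph{Step 1. The eikonal equation in the layer.} Let $\Xi(t,w)$ solve
\[
\partial_t\Xi=b(t,\tfrac14,\Xi),\qquad\Xi(0,w)=w .
\]
Since $|b|\le\epsilon\le\delta^{10}$, the map $\Xi$ is holomorphic for $t\in[0,T]_\delta$ and $|w|<\frac34\delta$, with $|\Xi-w|\le2\epsilon$ and $|\Xi_w-I|\le C\epsilon/\delta$. We use $w$ in place of $\omega$, and put $\mathcal Y(t,w)=Y(t,\Xi(t,w))$. Then
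\[
\mathcal Y_t=H_\xi|_{p=1/4},\qquad|\mathcal Y_w|+|\mathcal Y_w^{-1}|\le\mu^C .
\]

Let $\rho(t)$ be the value of $J$ at $p=\frac14$, $w=0$. By \eqref{jac}, $\rho=\exp(-\int_0^tH_UV\,dt')$ along this generator. Theorem \ref{thm21}(b),(c) and \eqref{F3} give
\begin{equation}\label{e1}
|\dot\rho|\le\Lambda^C|\rho|,\qquad\rho(t')\le C\Lambda\rho(t)\quad(0\le t\le t'\le T),\qquad\rho(T)<e^{-\Lambda}.
\end{equation}
They also show that $|J|$ is comparable to $|\rho|$ when $|p-\frac14|\le\Lambda^{-C}$. Let $T'$ be the first time at which $\rho=1/R'$. By \eqref{e1} it exists, and $T'\ge\Lambda^{-C}$.

Consider a graph $p=B(t,w)$, and write $k=\nabla_wB$ and $\mathbf e=\mathcal Y_w^{-T}k$. In the form $q=\phi'(t,y)$ it satisfies
\[
\nabla\phi'=\nabla\phi+hJ\mathbf e,\qquad D_t\phi'=D_t\phi+hJ(B_t-\mathcal Y_t\cdot\mathbf e).
\]
Hence \eqref{eik} for $\phi'$ is the Hamilton--Jacobi equation
\begin{equation}\label{e2}
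B_t+\HH(t,B,w,\nabla_wB)=0,
\end{equation}
where
\[
\HH(t,p,w,k)=\frac{H(U,\nabla\phi+hJ\mathbf e)-H(U,\nabla\phi)}{hJ}-\mathcal Y_t\cdot\mathbf e .
\]
The part of $\HH$ linear in $k$ is $(H_\xi-H_\xi|_{p=1/4})\cdot\mathbf e$, and
\[
\partial_p(U,\nabla\phi)=hJ(V,\nabla\log J)=O(\mu^C|J|).
\]
The rest of $\HH$ also contains the factor $J$. Therefore
\begin{equation}\label{e3}
\HH=\rho(t)\Big[(p-\tfrac14)\,\mathbf a(t,p,w)\cdot k+\tfrac12k\cdot\mathbf A(t,p,w,k)k\Big].
\end{equation}
Here the vector $\mathbf a$ and the symmetric matrix $\mathbf A$ are holomorphic for
\[
t\in[0,T]_{\mu^{-C}},\qquad|w|<\tfrac23\delta,\qquad|p-\tfrac14|+|k|<\mu^{-C},
\]
and they are bounded there by $\mu^C$, together with their derivatives of order at most three. At real points with $k=0$,
\begin{equation}\label{e4}
\mathbf A=\frac{hJ}\rho\,\mathcal Y_w^{-1}H_{\xi\xi}\mathcal Y_w^{-T}\ge\mu^{-C}I .
\end{equation}
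No constant here involves $R'$, although $\rho$ becomes as small as $1/R'$.

Let $\theta$ be a fixed negative power of $\mu$, small enough for the estimates of Steps 2 and 3. In those estimates the constants $C$ are independent of $\theta$.

\emph{Step 2. A characteristic graph across the whole layer.} Fix a smooth convex function $f$ on $\R^2$ with $f(x)=\frac12|x|^2$ for $|x|\le1$ and $|\nabla f|\le2$. Fix a cutoff $\chi$ with $0\le\chi\le1$, equal to $1$ for $|x|\le\frac18$ and supported in $|x|\le\frac14$. We solve \eqref{e2} backward in time from
\[
B(T',w)=\frac14-\frac{\theta^2}{R'}\,\chi\Big(\frac w\delta\Big)f\Big(\frac{R'w}\theta\Big).
\]
At time $T'$ we have $|B-\frac14|+|\nabla_wB|\le C\theta$ and $\nabla_w^2B\le C\theta\delta^{-1}I$.

The characteristic system is
\begin{equation}\label{e5}
\dot w=\HH_k,\qquad\dot k=-\HH_w-\HH_pk,\qquad\dot p=k\cdot\HH_k-\HH .
\end{equation}
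As long as $|p-\frac14|+|k|\le C\theta$, formula \eqref{e3} gives
\begin{equation}\label{e6}
|\dot k|+|\dot p|\le\mu^C\theta^2|\rho|,\qquad|\dot w|\le\mu^C\theta|\rho| .
\end{equation}
Since $|\rho|\le C\Lambda$, the bound on $p$ and $k$ persists down to $t=0$. The characteristics with $|w|\ge\delta/4$ are stationary, with $p=\frac14$ and $k=0$. So the solution remains smooth as long as $Q=\nabla_w^2B$ is bounded.

Differentiate \eqref{e2} twice. Along characteristics,
\[
-\dot Q=Q\HH_{kk}Q+QE_1+E_1^TQ+E_2 .
\]
The matrix $E_1$ is built from $\HH_{kw}$, $k\HH_{kp}$ and $\HH_p$. The matrix $E_2$ is built from $\HH_{ww}$, $k\HH_{wp}$ and $(k\otimes k)\HH_{pp}$. By \eqref{e3} and \eqref{e4},
\[
|E_1|\le\mu^C\theta,\qquad|E_2|\le\mu^C\theta^2,\qquad0\le\HH_{kk}\le\mu^CI .
\]
Let $\lambda_+$ and $\lambda_-$ be the largest and smallest eigenvalues of $Q$. For almost every $t$,
\[
-\dot\lambda_+\le\mu^C(\lambda_+^2+\theta^2),\qquad-\dot\lambda_-\ge-\mu^C\theta(|\lambda_-|+1).
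\]
The first inequality keeps $\lambda_+\le\mu^C\theta$ on $[0,T']$, and the second bounds $\lambda_-$ from below. Thus $B$ is smooth on $[0,T']$. Returning to the variable $\omega$, we obtain (a).

\emph{Step 3. The new front.} For $\omega'\in\mathbb C^2$ with $|\omega'|<\theta$, solve \eqref{e5} with
\[
w(T')=\frac{\omega'}{R'},\qquad k(T')=-\omega',\qquad p(T')=\frac14-\frac{\omega'\cdot\omega'}{2R'} .
\]
For real $\omega'$ these are characteristics of $B$. In this step $\hat t$ is the point of $[0,T']$ nearest to $t$. We integrate from $T'$ to $\hat t$ along the real axis and then straight to $t$. By \eqref{e6} the solution is holomorphic for $t\in[0,T']_\theta$, and
\[
|k+\omega'|+|p-\tfrac14|\le\mu^C\theta^2,\qquad|w|\le\mu^C\theta .
\]
With $\mathbf A_0(t)=\mathbf A(t,\frac14,0,0)$, it follows that
\[
\dot w=-\rho\,\mathbf A_0\omega'+O(\mu^C\theta^2|\rho|).
\]
By \eqref{e1}, the integral of $|\rho|$ along our path is at most $C\Lambda\rho(\hat t)$. Therefore
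\begin{equation}\label{e7}
w=S(\hat t)\omega'+O\big(\mu^C\theta^2\rho(\hat t)\big),\qquad S(t)=\frac{I}{R'}+\int_t^{T'}\rho\,\mathbf A_0\,dt' .
\end{equation}
For real $t$, \eqref{e1} also gives
\[
\rho(t)\le\frac1{R'}+\Lambda^C\int_t^{T'}\rho\,dt',\qquad\frac1{R'}+\int_t^{T'}\rho\,dt'\le C\Lambda\rho(t).
\]
Together with \eqref{e4}, this shows that the eigenvalues of the symmetric matrix $S(t)$ lie between $\mu^{-C}\rho(t)$ and $\mu^C\rho(t)$. Apply Cauchy's estimate to \eqref{e7}. For $|\omega'|<\theta/2$ we find $w_{\omega'}=S(\hat t)+O(\mu^C\theta\rho(\hat t))$, and hence
\begin{equation}\label{e8}
|w_{\omega'}|\le\mu^C\rho(\hat t),\qquad|w_{\omega'}^{-1}|\le\mu^C/\rho(\hat t).
\end{equation}

Define the new front by $Y'=\mathcal Y(t,w)$ and by the values of $\phi,U,V$ along these characteristics. We have
\[
Y'_t=\mathcal Y_t+\mathcal Y_w\HH_k=H_\xi(U,\nabla\phi+hJ\mathbf e)=H_\xi(U,\nabla\phi').
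\]
Equation \eqref{eik} holds by \eqref{e2}, and \eqref{tr} holds by Lemma \ref{lem31}. These identities extend from real to complex points by analytic continuation.

The characteristic with $\omega'=0$ is $w=k=0$, $p=\frac14$. So the function $r$ of the new front is $\rho$. Now \eqref{F1} follows from \eqref{e8}, and \eqref{F3} follows from \eqref{e1}. The derivatives of $U$ along the new front are $DU+V(D\phi'-D\phi)$, and $|D\phi'-D\phi|\le\mu^C\theta$. By Theorem \ref{thm21}(b), the first quantity in \eqref{F2} is therefore at most
\[
\beta+\epsilon+\mu^C\theta\le\beta+\Lambda^{-1},
\]
and $|V|\le\Lambda^C$. Fixing $\theta$, and then taking $C_3$ large, we obtain (b).

At $t=0$ the coordinates of the layer are $q=\phi_0(0,\omega)+hp$ and $y=Y(0,\omega)$. The point $P'$ is $p=\frac14$, $\omega=0$. By \eqref{F1}, \eqref{d1} and $h\ge\mu^{-C}$, this map has a holomorphic inverse on a ball of radius $\mu^{-C}$ about $P'$, with values in $|p-\frac14|<\frac1{20}$, $|\omega|<\delta/16$. The real points of this set satisfy $0<p<B_*$. By \eqref{b9}, $|U[0]|\le\Lambda^C$. Increasing $C_3$ if necessary, we obtain (c). Theorem \ref{thm22} is proved.

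\section{Estimates for the Initial Data}

We start with $U^{(0)}=0$ and the flat front
\[
Y=\omega,\qquad\phi_0=U_0=V_0=0,\qquad T_1=1 .
\]
It has type $(\Lambda_1,R_1,0)$ with $R_1=1$ and any $\Lambda_1\ge1$. Define
\begin{equation}\label{f1}
\Lambda_{n+1}=(\Lambda_nR_n)^{C_3},\qquad R_{n+1}=\exp\big((\log\Lambda_{n+1})^2\big).
\end{equation}
Then $\log R_{n+1}\le C(\log\Lambda_n)^4$. If $\Lambda_1$ is a large absolute constant, it follows that $e\le R_{n+1}\le e^{\Lambda_n}$ and $\sum\Lambda_n^{-1}\le\frac12$.

We can therefore apply Theorems \ref{thm21} and \ref{thm22} alternately. The $n$-th front has time $T_n$ and carries the $n$-th layer, with solution $U^{(n)}$. That layer contains the $(n+1)$-st front. The parameters $\Lambda_n,R_n,\delta_n,h_n$ do not depend on $L$. Since $h_n\le1/R_n$,
\begin{equation}\label{f2}
\sum_n\Lambda_n^Ah_n^\eta<\infty\qquad\text{for all }A,\eta>0 .
\end{equation}

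In the coordinates of the $n$-th layer let
\[
K_n=\{t=0,\ 0\le p\le\tfrac34,\ |\omega|\le\delta_n/2\}.
\]
Choose a cutoff $\chi_n(p,\omega)$ which equals $1$ on $\{0\le p\le\frac12,\ |\omega|\le\delta_n/4\}$, is supported in $\{-\frac14\le p\le\frac34,\ |\omega|\le\delta_n/2\}$, and has $C^3$ norm at most $\Lambda_n^C$. Define
\[
\mathbf U^{(n)}=\chi_n\,\mathbf 1_{\{p\ge0\}}\big(U^{(n)}[0]-U^{(n-1)}[0]\big).
\]

At $t=0$ the complex domain of the $n$-th layer is mapped into a ball of radius $C\Lambda_n\delta_n$ about the centre of the $n$-th front. For $n\ge2$, Theorem \ref{thm22}(c) shows that $U^{(n-1)}[0]$ is defined there. It also shows that, in the coordinates of the $n$-th layer,
\begin{equation}\label{f3}
K_{n+1}\subset\{t=0,\ B\le p<B_*\}\subset K_n .
\end{equation}
The inequality $p\ge B$ holds because $K_{n+1}$ lies on the side of the $(n+1)$-st front where $q$ is larger. By induction,
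\begin{equation}\label{f4}
\mathbf U^{(1)}+\dots+\mathbf U^{(n)}=U^{(n)}[0]\qquad\text{on }\{t=0,\ 0\le p<B_*\}.
\end{equation}

\begin{lem}\label{lem61}
For $1\le s<\frac52$ and $1\le\nu<\infty$, in the variables $(q,y)$,
\[
\|\mathbf U^{(n)}\|_{H^s\times H^{s-1}}\le C_s\Lambda_n^Ch_n^{\frac52-s},\qquad\|\mathbf U^{(n)}\|_{W^{2,\nu}\times W^{1,\nu}}\le\Lambda_n^Ch_n^{\frac1\nu}.
\]
\end{lem}

\begin{proof}
We drop the index $n$ from the parameters and put $\zeta=hp=q-\phi_0$. Note that $N+R^{-1}\le\Lambda^Ch$. By Theorem \ref{thm21}(a), at $t=0$
\[
U^{(n)}=U_0+V_0\zeta+\frac N{2h}\zeta^2 .
\]
By \eqref{b9} and Theorem \ref{thm21}(b), the second component of $U^{(n)}[0]$ differs from its value at $p=0$ by $O(\Lambda^Ch)$.

The old solution $U^{(n-1)}$ has the same value and the same first derivatives on the front. Its data are holomorphic and bounded by $\Lambda$ on a ball of radius $1/\Lambda$. By Taylor's formula in $q$,
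\[
U^{(n)}[0]-U^{(n-1)}[0]=\big(h^2p^2F_0(p,\omega),\ hpF_1(p,\omega)\big),
\]
where $F_0,F_1$ are holomorphic and $O(\Lambda^C)$. Hence
\[
\mathbf U^{(n)}=(h^2p_+^2\chi_nF_0,\ hp_+\chi_nF_1),\qquad\|\chi_nF_j\|_{C^3}\le\Lambda^C .
\]

We have $p_+^2\in H^s_{\rm loc}$ and $p_+\in H^{s-1}_{\rm loc}$ for $s<\frac52$. For $\sigma\ge0$, the dilation $\zeta=hp$ multiplies the $H^\sigma$ norm by at most $h^{1/2-\sigma}$. This gives the first bound in the variables $(\zeta,\omega)$. The change from $(\zeta,\omega)$ to $(q,y)$ and its inverse have derivatives of order at most three bounded by $\Lambda^C$, so it costs only another factor $\Lambda^C$.

For the second bound, the derivatives in question are $O(\Lambda^C)$ and are supported in a set of measure at most $h$.
\end{proof}

By \eqref{f2}, the series $(\mathbf U_0,\mathbf U_1)=\sum_n\mathbf U^{(n)}$ converges in all the spaces of Lemma \ref{lem61}, with bounds independent of $L$. Its sum is supported in $K_1\subset\{0\le q\le h_1,\ |y|\le\delta_1\}$. By \eqref{b1}, the corresponding data for \eqref{a3} are
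\begin{equation}\label{f5}
u_0=\kappa L^{-2}\mathbf U_0(-Lx^1,y),\qquad u_1=\kappa\big(L^{-3}\mathbf U_1+L^{-1}\partial_q\mathbf U_0\big)(-Lx^1,y).
\end{equation}
They have the support stated in Theorem \ref{thm1}. Since
\[
\|F(Lx^1,y)\|_{H^\sigma}\le L^{\sigma-\frac12}\|F\|_{H^\sigma}\qquad(\sigma\ge0),
\]
they satisfy \eqref{a4}. The same change of variables gives \eqref{a5}.

\section{Local Uniqueness and Blow-up}

Suppose that $u$ is an admissible solution on $[0,L]$ whose data agree with \eqref{f5} for $x^1>-1/L$. Let $U$ be the corresponding solution of \eqref{b2} on $0\le t\le1$. We show that $U$ coincides with $U^{(n)}$ in part of each layer.

\begin{lem}\label{lem71}
Let $0\le t(P)<1$, and let $\tilde U$ be a $C^{1,1}$ solution of \eqref{b2} near $P$ with $|\tilde U|<1$. Assume one of the following.

(i) $t(P)=0$, and $U[0]=\tilde U[0]$ near $P$.

(ii) $t(P)>0$, and $U=\tilde U$ near $P$ on $\{\Psi<\Psi(P)\}$, where $\Psi$ is smooth and $d\Psi(P)$ is future timelike for $G(\tilde U(P))$.

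Then $U=\tilde U$ near $P$.
\end{lem}

\begin{proof}
In case (i) put $\Psi=t$. The difference $F=U-\tilde U$ is continuous and vanishes at $P$. Near $P$,
\[
|G^{\alpha\beta}(U)\partial_\alpha\partial_\beta F|=\big|\big(G^{\alpha\beta}(\tilde U)-G^{\alpha\beta}(U)\big)\partial_\alpha\partial_\beta\tilde U\big|\le M|F|
\]
for some constant $M$. Write $X=(t,q,y)$, and let
\[
\mathcal R=\{\Psi(X)+|X-P|^2<\Psi(P)+\eta\}
\]
within a small fixed neighbourhood of $P$ in $\{t\ge0\}$. The support of $F$ meets $\overline{\mathcal R}$ only where $|X-P|^2\le\eta$. If $\eta$ is small, then on that ball both $dt$ and the outer conormal of the curved boundary of $\mathcal R$ are future timelike for $G(U)$.

Multiply the equation by the derivative of $F$ along a constant future timelike vector field, and integrate over $\mathcal R\cap\{t\le t'\}$. Add the corresponding identity for $F^2$. The integration by parts is legitimate because $F\in H^2_{\rm loc}$. The flux through the curved boundary has the favourable sign, and there is no contribution from $t=0$. If $\mathcal E(t)$ is the integral of $|\partial F|^2+F^2$ over the time slice of $\mathcal R$, we obtain
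\[
\mathcal E(t')\le M'\int_0^{t'}\big(1+\|\partial U(t)\|_{L^\infty}\big)\mathcal E(t)\,dt .
\]
Gronwall's inequality gives $\mathcal E=0$.
\end{proof}

Let $\Omega_0=\{0\le t<1,\ q<0\}$. For $n\ge1$, in the coordinates of the $n$-th layer, let
\[
\Omega_n=\{0\le t<T_{n+1},\ 0\le p<\min(B,B_*)\}.
\]

\begin{lem}\label{lem72}
$U=U^{(n)}$ on $\Omega_n$ for every $n\ge0$.
\end{lem}

\begin{proof}
We give the inductive step first. Let $n\ge1$, and assume the claim for $n-1$. The part $p=0$ of $\Omega_n$ lies on the $n$-th front. Near each of its points, the side $p<0$ is contained in $\Omega_{n-1}$, by Theorem \ref{thm22}(a),(b) or, for $n=1$, by definition. Let $\tilde U$ equal $U^{(n-1)}$ on that side and $U^{(n)}$ for $p\ge0$. The two functions and their first derivatives agree on the front. So $\tilde U$ is a $C^{1,1}$ solution near $\Omega_n$, and $U=\tilde U$ for $p<0$.

By \eqref{f3}, the terms $\mathbf U^{(j)}$ with $j>n$ vanish near $\Omega_n\cap\{t=0\}$. Hence \eqref{f4} shows that $U$ and $\tilde U$ have the same Cauchy data near this set.

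On $\Omega_n$ consider
\[
\Psi=At-\log(T_{n+1}-t)-\log(B_*-p)-\log(B-p).
\]
Its differential is
\[
d\Psi=\Big(A+\frac1{T_{n+1}-t}\Big)dt+\frac{d(p-B_*)}{B_*-p}+\frac{d(p-B)}{B-p}.
\]
The covector $d(p-B)$ is future causal on $p=B$, and $U^{(n)}$ is smooth on the compact closure of $\Omega_n$. So at any point of $\Omega_n$ this covector lies within distance $M_n(B-p)$ of the future causal cone of $G(U^{(n)})$, for some constant $M_n$. The same holds for $B_*$, by Theorem \ref{thm21}(d). Since $dt$ lies in the interior of this convex cone, $d\Psi$ is future timelike on $\Omega_n$ when $A$ is large.

Suppose that ${\rm supp}(U-\tilde U)$ meets $\Omega_n$. The function $\Psi$ tends to $+\infty$ at the boundary points which do not belong to $\Omega_n$. It therefore attains its minimum over this intersection at some point $P$. Near $P$ the support is contained in $\Omega_n$, and hence in $\{\Psi\ge\Psi(P)\}$. Lemma \ref{lem71} shows that $U=\tilde U$ near $P$, a contradiction.

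For $n=0$ the data vanish for $q<0$. The same argument applies with $\tilde U=0$, with $p-B$ replaced by $q$, and with $p-B_*$ replaced by $x^0+\sqrt{1+|x|^2}-M$ for arbitrary $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The support property and the bounds \eqref{a4}, \eqref{a5} were proved in section 6. Suppose that $u$ exists as above. Let $\gamma(t)$ be the central generator of the $(n+1)$-st front. For $t<T_{n+1}$, the point $\gamma(t)$ lies in the closure of the interior of the time slice of $\Omega_n$. By Lemma \ref{lem72},
\[
|\partial_qU^{(n)}(\gamma(t))|\le\|\partial_qU(t)\|_{L^\infty}\qquad\text{for almost every }t<T_{n+1}.
\]
Since $r(T_{n+1})=1/R_{n+1}$ on that front,
\[
\log R_{n+1}=\int_0^{T_{n+1}}H_U\,\partial_qU^{(n)}(\gamma(t))\,dt\le2\int_0^1\|\partial_qU(t)\|_{L^\infty}\,dt .
\]
The right side is finite by Definition \ref{def1}, and it is independent of $n$. The left side tends to infinity. This contradiction proves the theorem.
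\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We use the following form of the theorem of Smith and Tataru \cite{ST}. Under our assumptions on $a$, for $s>2$ and $M>0$ there is $T>0$ such that all data of norm at most $M$ in $H^s\times H^{s-1}$ have a unique solution in $C([0,T];H^s)\cap C^1([0,T];H^{s-1})$ with $\partial u\in L^2([0,T];L^\infty)$.

Thus $T^*>0$, the maximal solution is admissible on compact subintervals of $[0,T^*)$, and its norm tends to infinity at $T^*$ if $T^*<\infty$. For the data of Theorem \ref{thm1} we conclude that $T^*\le L$. Choosing $L$ by $C_sL^{s-5/2}=\varepsilon$ gives (i).

For (ii) it suffices to approximate compactly supported data. After a translation, assume that their support lies in $x^1\le-1$. Add to them the data of Theorem \ref{thm1}. The sum agrees with the latter on $x^1>-1/L$, so it has $T^*\le L$. By \eqref{a4}, it converges to the given data as $L\to\infty$.
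\end{proof}

\end{document}
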